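\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[left=3cm,right=3cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\bY}{\mathbf Y}
\newcommand{\df}{\mathsf d}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
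\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Hyperbolic systems with rough flux]{A priori estimates for hyperbolic systems with rough flux,\\ with application to nonlinear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study strictly hyperbolic systems of two conservation laws $\dd u+\partial_xf(u)\,\dd z=0$ driven by an arbitrary continuous path $z$. Our main tool is an a priori estimate which does not involve the length of the path: the net flux of any entropy along a closed loop of $z$ is bounded by the size of the loop times the entropy dissipated during it. This leads to an intrinsic notion of solution and extends DiPerna's compactness theorem to rough fluxes. As an application, we obtain global pathwise entropy solutions of the equations of nonlinear elasticity, for all bounded data and all continuous paths, together with weak--strong uniqueness.
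\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of Lyons \cite{Ly}, one has tried to describe the solution of a differential equation as a robust function of the signal that drives it. For scalar conservation laws this programme has been very successful. Lions, Perthame and Souganidis \cite{LPS1} proved that $\dd u+\operatorname{div}A(u)\,\dd z=0$ is well posed for every continuous path $z$. Deya, Gubinelli, Hofmanov\'a and Tindel \cite{DGHT}, building on \cite{BG}, treated space-dependent fluxes by a method close to classical PDE theory. They use a weak formulation in the style of Davie \cite{Da}, an a priori bound on its remainder, and compactness. The surrounding literature includes the following lines of work.
\begin{itemize}
\item Space-dependent fluxes, forcing terms and nonlinear diffusion are studied by transforming the equation or the test functions in \cite{LPS2,GS,FG,Ho,FeG}.
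\item The method of \cite{BG,DGHT} has been extended to linear transport with drivers of arbitrary roughness by Nilssen and Vean \cite{NV}.
\item For a convex scalar flux in one dimension, most of the oscillations of the signal cancel exactly. See Gassiat and Gess \cite{GG} and Hoel, Karlsen, Risebro and Storr{\o}sten \cite{HKRS}.
\item Systems from compressible fluid mechanics have been considered with a stochastic force \cite{BV} or with a linear transport noise \cite{BFHZ}.
\end{itemize}

Among these results, those in which the signal multiplies a nonlinear flux concern a single equation. The conservation laws of continuum mechanics, however, are systems. In this paper we consider
\begin{equation}\label{eq:main}
\dd u+\partial_xf(u)\,\dd z=0,\qquad u(0)=u_0,\qquad t>0,\ x\in\R,
\end{equation}
where $u$ takes values in $\R^2$, the flux $f$ is strictly hyperbolic, and $z:[0,\infty)\to\R$ is merely continuous. To our knowledge, no global existence result with shocks was available for such a system, even when $z$ is a Brownian path.

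The difficulty is already visible for piecewise linear $z$. Solving \eqref{eq:main} then means alternating between the entropy evolutions of $f$ and of $-f$, which are not inverse to each other once shocks are present. The usual estimates for systems deteriorate with the length of $z$ or with the number of reversals. The scalar theory avoids this because its kinetic formulation is a transport equation with a known velocity, whereas for a system the kinetic velocity depends on the solution. Davie's expansion does not close either: its second order term is $\partial_x(Df(u)^2\partial_xu)$, which has no meaning for a bounded function $u$. It is not even clear that a small signal has a small effect, since shocks could conceivably convert many small oscillations of $z$ into a large drift.

\smallskip
Our contributions are the following.

\smallskip\noindent
$\bullet$ We prove an a priori estimate which is uniform over all Lipschitz paths (Theorem \ref{thm:apriori}). If $u$ is a bounded entropy solution, $q$ is an entropy flux and $z_s=z_t$, then, locally in space,
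\begin{equation}\label{eq:intro}
\Big\|\int_s^tq(u_r)\,\dd z_r\Big\|_{L^1_x}\lesssim\Big(\osc_{[s,t]}z\Big)\cdot\big(\text{entropy dissipated during }[s,t]\big).
\end{equation}
This requires neither small data, nor bounded variation, nor genuine nonlinearity.

\smallskip\noindent
$\bullet$ We derive an intrinsic formulation of \eqref{eq:main} for every continuous $z$ (Definition \ref{def:path}). As in \cite{DGHT}, it consists of a local approximation and a remainder which is negligible with respect to a control. The approximation is obtained by erasing the loops of $z$, and the control is the entropy dissipation.

\smallskip\noindent
$\bullet$ We extend DiPerna's theorem \cite{DP} to continuous paths (Theorem \ref{thm:main}). Bounded Wong--Zakai approximations are compact in $C([0,T];L^1_\loc)$, and their limits are solutions. In particular, the system of nonlinear elasticity has a global solution for all bounded data and all continuous $z$ (Corollary \ref{cor:elast}).

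\smallskip\noindent
$\bullet$ We show that a solution coincides with the classical one whenever the latter exists.

\smallskip
Two limitations are shared with DiPerna's theorem, which is the case $z_t=t$. We need an $L^\infty$ bound, which in applications comes from an invariant region. And we do not prove uniqueness among general bounded solutions.

Several ingredients come from earlier work. The discontinuous entropies of Section \ref{sec:general} are those of Perthame and Tzavaras \cite{PT}; their kinetic formulation was recently developed by Ancona, Marconi and Talamini \cite{AMT}. The exponential entropies go back to Lax \cite{La}. Using primitives of conserved densities as coordinates, so that a kinetic equation becomes stationary, is an idea from generalized hydrodynamics, due to Doyon, Spohn and Yoshimura \cite{DSY} and H\"ubner and Doyon \cite{HD}. There is no dissipation in that setting, and \cite{HD} inverts the change of coordinates by a contraction argument. For large solutions of \eqref{eq:main} we replace the contraction by a positivity argument. Finally, our proof shows in passing that entropy solutions are strongly continuous in time. For genuinely nonlinear systems and $z_t=t$ this is due to Talamini \cite{Ta}.

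\subsection*{Outline of the paper}
Section \ref{sec:general} contains the notation and an estimate for linear functionals on entropies. Solutions are defined, and the main results stated, in Section \ref{sec:pres}. Weak--strong uniqueness is proved in Section \ref{sec:uniq}. Section \ref{sec:apriori} is devoted to the a priori estimates, and Section \ref{sec:exist} to compactness and existence.

\section{General estimates for functionals on entropies}\label{sec:general}

\subsection{Notation}
The following assumption is in force throughout the paper.

\begin{hypothesis}\label{hyp:f}
The flux $f$ is smooth on an open convex set $\mathcal U\subset\R^2$, and $K\subset\mathcal U$ is compact. On a neighbourhood of $K$ there are smooth coordinates $w=(w_1,w_2)$ and smooth functions $\lambda_1<\lambda_2$ such that
\[
Dw_i\,Df=\lambda_i\,Dw_i,\qquad w(K)=[a_1,b_1]\times[a_2,b_2],\qquad a_i<b_i .
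\]
Moreover, there is a smooth pair $P_*=(\eta_*,q_*)$ on $\mathcal U$ with $Dq_*=D\eta_*Df$ and $D^2\eta_*>0$.
\end{hypothesis}

We regard functions on $K$ as functions of $w$ and set $\partial_i=\partial/\partial w_i$. An \emph{entropy pair} is a map $P=(\eta_P,q_P)\in C^2(K;\R^2)$ such that $\partial_iq_P=\lambda_i\partial_i\eta_P$ for $i=1,2$. These pairs form a separable Banach space $\cE$ with norm $\|P\|=\|\eta_P\|_{C^2}+\|q_P\|_{C^2}$, and $\cE^*$ is its dual. We call $P$ \emph{convex} if the Hessian of $\eta_P$ in the variable $u$ is nonnegative on $K$.

Constants $c,C>0$, and those implicit in $\lesssim$, depend only on the objects in Hypothesis \ref{hyp:f} unless stated otherwise. We write $\delta g_{st}=g_t-g_s$ and $\omega_{st}=\osc_{[s,t]}z$. If $B$ is a compact interval, $B^r$ is its closed $r$-neighbourhood. We fix an even smooth probability density $\rho$ supported in $[-1,1]$, and put $\rho_d=d^{-1}\rho(\cdot/d)$.

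Entropies are the solutions of the linear wave equation
\[
(\lambda_2-\lambda_1)\,\partial_1\partial_2\eta=\partial_2\lambda_1\,\partial_1\eta-\partial_1\lambda_2\,\partial_2\eta,
\]
and they determine their flux up to a constant. We use the classical solution of the Goursat problem. Smooth data on two lines $\{w_1=\xi\}$ and $\{w_2=\zeta\}$, agreeing at the intersection, define a smooth solution. It is unique in $C^2$ and depends smoothly on parameters.

\subsection{Kinetic entropies}

\begin{definition}
A pair $P$ is \emph{$i$-adapted at $\xi$} if $q_P=\lambda_i\eta_P$ on $\{w_i=\xi\}$. An \emph{$i$-family} is a collection of pairs $(\Phi^\xi)_{\xi\in[a_i,b_i]}$, smooth in $(\xi,w)$, such that $\Phi^\xi$ is $i$-adapted at $\xi$ and $\eta_{\Phi^\xi}>0$ on $K$.
\end{definition}

Suppose that each $\Phi^\xi$ is $i$-adapted at $\xi$ and that $g\in C^1[a_i,b_i]$. Differentiation shows that $\int_{\xi_0}^{w_i}g(\xi)\Phi^\xi\,\dd\xi$ is an entropy pair. It vanishes on $\{w_i=\xi_0\}$, so it is $i$-adapted at $\xi_0$. We set
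\[
\Phi_+[g]=\int_{a_i}^{w_i}g(\xi)\Phi^\xi\,\dd\xi,\qquad\Phi_-[g]=\int_{w_i}^{b_i}g(\xi)\Phi^\xi\,\dd\xi .
\]
For a fixed family, the norms of these pairs are bounded by a multiple of $\|g\|_{C^1}$.

\begin{lemma}\label{lem:fam}
There exists an $i$-family. Every smooth pair $P$ which is $i$-adapted at $\xi_0$ and has $\eta_P>0$ on $K$ equals $\Phi^{\xi_0}$ for some $i$-family $\Phi$. The traces on $\{w_i=\xi_0\}$ of the pairs which are $i$-adapted at $\xi_0$ form a one-dimensional space.
\end{lemma}

\begin{proof}
Take $i=1$. Since $\partial_2(q-\lambda_1\eta)=(\lambda_2-\lambda_1)\partial_2\eta-\eta\,\partial_2\lambda_1$, a pair is adapted at $\xi$ exactly when $q=\lambda_1\eta$ at $(\xi,a_2)$ and $\eta(\xi,\cdot)$ solves a homogeneous linear first order ODE. Given a smooth $\eta_0>0$ on $[a_1,b_1]$, the Goursat problem therefore provides a unique pair $\Psi^\xi$, adapted at $\xi$, whose entropy equals $\eta_0$ on $\{w_2=a_2\}$. It is smooth in $(\xi,w)$, and its entropy is positive on $\{w_1=\xi\}$. This gives the last assertion. Now put
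\[
\Theta^\xi=\Psi^\xi+\int_\xi^{w_1}\kappa\sinh(\kappa(\xi'-\xi))\,\Psi^{\xi'}\,\dd\xi' .
\]
This is the integral of $\Psi^{\xi'}$ against a positive measure of mass $\cosh\kappa(w_1-\xi)$, under which the mean of $|\xi'-w_1|$ is at most $1/\kappa$. Hence
\[
\Theta^\xi(w)=\cosh\kappa(w_1-\xi)\,\big(\Psi^{w_1}(w)+O(1/\kappa)\big),
\]
and $\Theta$ is a $1$-family for large $\kappa$. For the second assertion choose $\eta_0=\eta_P(\cdot,a_2)$. Then $\Psi^{\xi_0}=P$, and $\Psi^\xi$ has positive entropy for $\xi$ near $\xi_0$. It remains to interpolate between $\Psi$ and $\Theta$ with a cut-off in $\xi$.
\end{proof}

From now on we fix a $1$-family $\Theta$ and a $2$-family $\tilde\Theta$.

\begin{lemma}\label{lem:rep}
For every $(\xi_0,\zeta_0)\in w(K)$, each $P\in\cE$ can be written as
\begin{equation}\label{eq:rep}
P=\alpha\,\Theta^{\xi_0}+\tilde\alpha\,\tilde\Theta^{\zeta_0}+\int_{\xi_0}^{w_1}g(\xi)\Theta^\xi\,\dd\xi+\int_{\zeta_0}^{w_2}\tilde g(\zeta)\tilde\Theta^\zeta\,\dd\zeta,
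\end{equation}
with $|\alpha|+|\tilde\alpha|+\|g\|_{C^1}+\|\tilde g\|_{C^1}\lesssim\|P\|$. If $P$ is smooth, so are $g$ and $\tilde g$.
\end{lemma}

\begin{proof}
The vectors $(1,\lambda_1)$ and $(1,\lambda_2)$ are independent, so we can choose $\alpha,\tilde\alpha$ such that \eqref{eq:rep} holds at $(\xi_0,\zeta_0)$. On $\{w_2=\zeta_0\}$ the last term vanishes. Differentiating the first component of \eqref{eq:rep} along this line gives a Volterra equation of the second kind, which determines $g$. The function $\tilde g$ is found in the same way. Uniqueness for the Goursat problem concludes the proof.
\end{proof}

Approximating $g$ and $\tilde g$, we see that smooth pairs are dense in $\cE$. The same proof applies with any $1$-family $\Phi$ in place of $\Theta$. It shows that the pairs vanishing on $\{w_1\geq\xi_0\}$ are exactly the pairs $\Phi_-[g]$, where $g=0$ on $[\xi_0,b_1]$ if $\xi_0<b_1$, and $g$ is arbitrary if $\xi_0=b_1$.

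\subsection{A rigidity estimate}
For an $i$-family $\Phi$ and $\ell\in\cE^*$, define the \emph{defect}
\begin{equation}\label{eq:defect}
\df_\Phi(\ell)=\sup_{\|g\|_{C^1}\leq1}\Big\{\ell(\Phi_+[g])-\int_{a_i}^{b_i}\big(g(\xi)\,\ell(\Phi^\xi)\big)^+\,\dd\xi\Big\}.
\end{equation}
It is nonnegative, positively homogeneous, Lipschitz, and weak-$*$ lower semicontinuous on bounded sets. If $\df_\Phi(\ell)=0$, there are bounded measurable functions $k^\Phi_\pm$ such that
\begin{equation}\label{eq:k}
\ell(\Phi_\pm[g])=\int g\,k^\Phi_\pm\,\dd\xi,\qquad k_\pm^\Phi(\xi)\text{ lies between }0\text{ and }\ell(\Phi^\xi).
\end{equation}
For $k_+^\Phi$ this follows by applying \eqref{eq:defect} to $g$ and $-g$, and then $k_-^\Phi(\xi)=\ell(\Phi^\xi)-k_+^\Phi(\xi)$.

In our application, $\ell(P)$ is the net flux of $\eta_P$ across a curve in space-time. Condition \eqref{eq:k} says that the states above and below the level $w_i=\xi$ cross the curve in the same direction. The next result shows that two fluxes then control all the others.

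\begin{proposition}\label{prop:rigid}
There are smooth pairs $E_1,E_2$ satisfying
\begin{equation}\label{eq:E}
\eta_{E_1}>0,\qquad\eta_{E_2}>0,\qquad q_{E_1}/\eta_{E_1}<q_{E_2}/\eta_{E_2}\qquad\text{on }K,
\end{equation}
and a finite set $\mathcal F$ of families containing $\Theta$ and $\tilde\Theta$, such that, with $\df=\sum_{\Phi\in\mathcal F}\df_\Phi$,
\begin{equation}\label{eq:rigid}
\|\ell\|\lesssim|\ell(E_1)|+|\ell(E_2)|+\df(\ell)\qquad\text{for all }\ell\in\cE^*.
\end{equation}
\end{proposition}

\begin{proof}
In the first three steps we assume that $\df_\Phi(\ell)=0$ for all families $\Phi$.

\step{Step 1: A sign property.} Let $\xi_*$ be the largest $\xi\in[a_1,b_1]$ such that $k^\Phi_-=0$ a.e.\ on $[a_1,\xi]$. By the observation after Lemma \ref{lem:rep}, this condition means that $\ell$ annihilates all pairs vanishing on $\{w_1\geq\xi\}$. So $\xi_*$ does not depend on the $1$-family $\Phi$. Let $\mathcal C$ be the cone of smooth pairs which are $1$-adapted at $\xi_*$ and have positive entropy on $\{w_1\geq\xi_*\}$. We claim that $\ell$ does not take both signs on $\mathcal C$.

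If $\xi_*=b_1$, then $\ell(P)$ depends only on the trace of $P$ on $\{w_1=b_1\}$, and the claim follows from Lemma \ref{lem:fam}. Let $\xi_*<b_1$, and let $P\in\mathcal C$ satisfy $\ell(P)>0$. Add to $P$ a large multiple of $\Theta_-[g]$, where $g$ is smooth, positive on $[a_1,\xi_*)$ and zero on $[\xi_*,b_1]$. This leaves $\ell(P)$ unchanged and makes $\eta_P$ positive on $K$. Thus $P=\Phi^{\xi_*}$ for some $1$-family $\Phi$. By \eqref{eq:k} and the definition of $\xi_*$, for small $\ep$ the function $k_-^\Phi$ is nonnegative and not a.e.\ zero on $[\xi_*,\xi_*+\ep]$.

Put $g_\ep(\xi)=((\xi_*+\ep-\xi)^+)^2$ and write $\Theta_-[g_\ep]=\Phi_-[\hat g_\ep]$, with $\hat g_\ep=0$ on $[\xi_*+\ep,b_1]$. Differentiating this identity along $\{w_2=a_2\}$ and using Gronwall's lemma, we get
\[
\hat g_\ep(\xi)=\frac{\eta_{\Theta^\xi}(\xi,a_2)}{\eta_{\Phi^\xi}(\xi,a_2)}\,g_\ep(\xi)+O_\Phi\Big(\int_\xi^{b_1}g_\ep\Big).
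\]
On $[\xi_*,\xi_*+\ep)$ the last integral is at most $\ep g_\ep(\xi)$. Hence $\hat g_\ep>0$ there, and
\[
\ell(\Theta_-[g_\ep])=\int_{\xi_*}^{\xi_*+\ep}\hat g_\ep\,k_-^\Phi\,\dd\xi>0\qquad\text{for all small }\ep .
\]
The left hand side does not involve $P$. An element of $\mathcal C$ on which $\ell$ is negative would give the opposite inequality, so the claim is proved.

\step{Step 2: Domination.} Let $P$ be smooth and $1$-adapted at $\xi_*$, and let $P'\in\mathcal C$. Applying Step 1 to $A'P'\pm P$ with $A'>A$ gives
\begin{equation}\label{eq:dom}
|\eta_P|\leq A\,\eta_{P'}\ \text{ on }\{w_1\geq\xi_*\}\quad\Longrightarrow\quad|\ell(P)|\leq A\,|\ell(P')| .
\end{equation}
The same holds for $2$-adapted pairs at some level $\zeta_*$. We apply this to the terms of \eqref{eq:rep} with base point $(\xi_*,\zeta_*)$. By density of smooth pairs,
\begin{equation}\label{eq:two}
\|\ell\|\lesssim|\ell(\Theta^{\xi_*})|+|\ell(\tilde\Theta^{\zeta_*})| .
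\end{equation}

\step{Step 3: Choice of $E_1$ and $E_2$.} For $\kappa\geq1$ set
\[
E_1=e^{\kappa a_1}\Theta^{a_1}+\int_{a_1}^{w_1}\kappa e^{\kappa\xi'}\Theta^{\xi'}\,\dd\xi',
\]
and define $E_2$ from $\tilde\Theta$ in the same way. Integrating by parts on $[a_1,\xi]$, we find for every $\xi$
\begin{equation}\label{eq:lax}
e^{-\kappa\xi}E_1=\Big(\Theta^\xi+\int_\xi^{w_1}\kappa e^{\kappa(\xi'-\xi)}\Theta^{\xi'}\,\dd\xi'\Big)-\int_{a_1}^\xi e^{\kappa(\xi'-\xi)}\partial_{\xi'}\Theta^{\xi'}\,\dd\xi' .
\end{equation}
The last term is a pair of norm $O(1/\kappa)$. Evaluating on $\{w_1=\xi\}$ gives $q_{E_1}/\eta_{E_1}=\lambda_1+O(1/\kappa)$, and similarly for $E_2$. So \eqref{eq:E} holds for large $\kappa$.

For $\xi=\xi_*$, the pair in brackets belongs to $\mathcal C$, and its entropy dominates that of $\Theta^{\xi_*}$ on $\{w_1\geq\xi_*\}$. If $\ell(E_1)=0$, then \eqref{eq:dom} and \eqref{eq:lax} give $|\ell(\Theta^{\xi_*})|\lesssim\|\ell\|/\kappa$. If also $\ell(E_2)=0$, then \eqref{eq:two} gives $\|\ell\|\leq C\|\ell\|/\kappa$, with $C$ independent of $\ell$ and $\kappa$. We fix $\kappa>C$ large enough for \eqref{eq:E}, and conclude that $\ell=0$.

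\step{Step 4: Compactness.} Now let $\ell$ be arbitrary, and put $p(\ell)=\sup_\xi|\ell(\Theta^\xi)|+\sup_\zeta|\ell(\tilde\Theta^\zeta)|$. Lemma \ref{lem:rep} with base point $(a_1,a_2)$ yields
\[
\|\ell\|\leq C_1\big(p(\ell)+\df_\Theta(\ell)+\df_{\tilde\Theta}(\ell)\big).
\]
Since $p$ is weak-$*$ continuous on bounded sets, $\mathcal S=\{\|\ell\|\leq1,\ p(\ell)\geq1/(2C_1)\}$ is weak-$*$ compact. By Step 3, at each point of $\mathcal S$ one of the lower semicontinuous functions $|\ell(E_1)|+|\ell(E_2)|+\df_\Phi(\ell)$ is positive. Hence a finite sum of them is bounded below on $\mathcal S$ by a positive constant. If $\|\ell\|=1$ and $\ell\notin\mathcal S$, then $\df_\Theta(\ell)+\df_{\tilde\Theta}(\ell)\geq1/(2C_1)$. Estimate \eqref{eq:rigid} follows by homogeneity.
\end{proof}

\section{Rough systems I: Presentation}\label{sec:pres}

We begin with the classical notion of solution.

\begin{definition}\label{def:ent}
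Let $z$ be locally Lipschitz and let $u_0:\R\to K$ be measurable. A measurable $u:[0,\infty)\times\R\to K$ is an \emph{entropy solution} of \eqref{eq:main} if, for every convex $P\in\cE$,
\[
\mu_P(\phi):=\iint\big(\eta_P(u)\,\partial_t\phi+\dot z\,q_P(u)\,\partial_x\phi\big)\,\dd x\,\dd t+\int\eta_P(u_0)\,\phi(0,x)\,\dd x
\]
defines a nonnegative measure on $[0,\infty)\times\R$. We call $\mu=\mu_{P_*}$ the \emph{dissipation}.
\end{definition}

The pairs $C\|P\|P_*\pm P$ are convex. Hence $\mu_P$ is a measure for every $P\in\cE$, and
\begin{equation}\label{eq:muP}
|\mu_P|\lesssim\|P\|\,\mu .
\end{equation}
When $P$ is a component of $(u,f(u))$ we have $\mu_P=0$, and we always use the weakly continuous representative of $u$. The function $t\mapsto\eta_P(u_t)$ has one-sided essential weak-$*$ limits at every time. We call $t>0$ \emph{regular} if $u_t$ takes values in $K$ and both limits equal $\eta_P(u_t)$ for all $P$. Almost every time is regular. The \emph{net flux} $J_{st}(x)\in\cE^*$ is defined for a.e.\ $x$ by
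\[
J_{st}(x)(P)=\int_s^tq_P(u_r(x))\,\dot z_r\,\dd r .
\]

For a continuous path, we approximate this integral by keeping only the first visit to each level. If $h$ lies between $z_s$ and $z_t$, let $\tau_s(h)=\inf\{r\geq s:z_r=h\}$. For a bounded Borel function $F$ of time, set
\[
\cI_{st}(F)=\int_{z_s}^{z_t}F_{\tau_s(h)}\,\dd h .
\]

\begin{definition}\label{def:path}
Let $z$ be continuous. A function $u\in C([0,\infty);L^1_\loc(\R))$, with values in $K$ and initial value $u_0$, is a \emph{pathwise entropy solution} of \eqref{eq:main} if the following holds. For every $P\in\cE$ there are $J^P\in C([0,\infty);L^\infty(\R))$ and a locally finite measure $\mu_P$, nonnegative when $P$ is convex, such that for all $s<t$
\begin{equation}\label{eq:bal}
\delta\eta_P(u)_{st}+\partial_x\,\delta J^P_{st}=-\mu_P((s,t]\times\cdot),\qquad\delta J^P_{st}=\cI_{st}(q_P(u))+J^{P,\natural}_{st}.
\end{equation}
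Moreover, there is a constant $C$ such that, with $\mu=\mu_{P_*}$, for all $P$, all $s<t$ and all compact intervals $B$,
\begin{equation}\label{eq:rem}
\|J^{P,\natural}_{st}\|_{L^1(B)}\leq C\,\|P\|\,\omega_{st}\,\mu\big((s,t]\times B^{C\omega_{st}}\big).
\end{equation}
\end{definition}

\begin{remark}
By \eqref{eq:rem}, $\delta J^P_{st}$ is the limit in $L^1_\loc$ of the sums $\sum_j\cI_{t_jt_{j+1}}(q_P(u))$ along any sequence of partitions of $[s,t]$ with vanishing mesh. Thus $\delta J^P$ and $\mu_P$ are determined by $u$, and $\delta J^P_{st}$ gives a meaning to $\int_s^tq_P(u)\,\dd z$. If $z$ is locally Lipschitz, the sums converge to the Lebesgue integral, because $u$ is continuous in time. A pathwise entropy solution is then an entropy solution.
\end{remark}

\subsection{The main results}
Our first result uses only Hypothesis \ref{hyp:f}. Its constant does not depend on the path or on the solution.

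\begin{theorem}\label{thm:apriori}
Let $z$ be locally Lipschitz and let $u$ be an entropy solution with values in $K$. For all $s<t$, all $P\in\cE$ and all compact intervals $B$,
\begin{gather}
\|J_{st}(x)\|\leq C\,\omega_{st}\ \text{ for a.e. }x,\qquad\mu([s,t]\times B)\leq C\,(|B|+\omega_{st}),\label{eq:ap1}\\
\big\|J_{st}(P)-\cI_{st}(q_P(u))\big\|_{L^1(B)}\leq C\,\|P\|\,\omega_{st}\,\mu\big([s,t]\times B^{C\omega_{st}}\big).\label{eq:ap2}
\end{gather}
\end{theorem}

\begin{remark}
The form of \eqref{eq:ap2} is optimal. Take for one of the equations Burgers' equation, with a stationary shock between the states $\pm a$. Let $z$ increase by $\omega$ and then return to its initial value. The dissipation of $u^2/2$ is $\frac23a^3\omega$, and the net flux of $u$ has $L^1$ norm $\frac13a^3\omega^2$.
\end{remark}

For compactness we need the condition under which compensated compactness \cite{Tar} works in the classical case.

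\begin{hypothesis}\label{hyp:red}
Every probability measure $\nu$ on $K$ such that
\[
\langle\nu,\eta_Pq_{P'}-\eta_{P'}q_P\rangle=\langle\nu,\eta_P\rangle\langle\nu,q_{P'}\rangle-\langle\nu,\eta_{P'}\rangle\langle\nu,q_P\rangle\qquad\text{for all }P,P'\in\cE
\]
is a Dirac mass.
\end{hypothesis}

DiPerna \cite{DP} proved that Hypothesis \ref{hyp:red} holds if the system is genuinely nonlinear, that is, if $\partial_1\lambda_1$ and $\partial_2\lambda_2$ do not vanish on $K$. He also proved it for the elasticity system \eqref{eq:elast} below, when $\sigma'>0$ and $\sigma''$ vanishes at only one point. See also \cite{Se,Daf}.

\begin{theorem}\label{thm:main}
Assume Hypotheses \ref{hyp:f} and \ref{hyp:red}. Let $z:[0,\infty)\to\R$ be continuous and let $u_0:\R\to K$ be measurable.
\begin{enumerate}
\item[\emph{(i)}] Let $z^n$ be locally Lipschitz paths converging locally uniformly to $z$, and let $u_0^n\to u_0$ in $L^1_\loc$. Let $u^n$ be any corresponding entropy solutions with values in $K$. Then $u^n\in C([0,\infty);L^1_\loc)$, and a subsequence converges in $C([0,T];L^1_\loc)$, for every $T$, to a pathwise entropy solution of \eqref{eq:main}.
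\item[\emph{(ii)}] If $K$ is convex, then \eqref{eq:main} has a pathwise entropy solution on $[0,\infty)$.
\item[\emph{(iii)}] Let $U:z([0,T])\times\R\to K$ be a Lipschitz solution of $\partial_hU+\partial_xf(U)=0$. Then every pathwise entropy solution $u$ satisfies
\[
\sup_{t\leq T}\int e^{-|x|}\,|u_t-U_{z_t}|^2\,\dd x\leq C'\int e^{-|x|}\,|u_0-U_{z_0}|^2\,\dd x .
\]
Here $C'$ depends on the system, the Lipschitz constant of $U$, the constant in \eqref{eq:rem}, $T$, and the modulus of continuity of $z$ on $[0,T]$.
\end{enumerate}
\end{theorem}

\subsection{Nonlinear elasticity}
Consider the system for the strain $\gamma$ and the velocity $v$,
\begin{equation}\label{eq:elast}
\dd\gamma-\partial_xv\,\dd z=0,\qquad\dd v-\partial_x\sigma(\gamma)\,\dd z=0 .
\end{equation}

\begin{corollary}\label{cor:elast}
Let $\sigma\in C^\infty(\R)$ satisfy $\sigma'>0$ and $\gamma\sigma''(\gamma)>0$ for $\gamma\neq0$. For every continuous path $z$ and every $(\gamma_0,v_0)\in L^\infty(\R;\R^2)$, system \eqref{eq:elast} has a global bounded pathwise entropy solution.
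\end{corollary}

\begin{proof}
Put $\Sigma(\gamma)=\int_0^\gamma\sqrt{\sigma'}$. Then $w=(v+\Sigma(\gamma),v-\Sigma(\gamma))$ is a diffeomorphism of $\R^2$ consisting of Riemann invariants, with speeds $\mp\sqrt{\sigma'}$. The energy $v^2/2+\int_0^\gamma\sigma$ is an entropy with positive Hessian. The rectangle $K=w^{-1}([-M,M]^2)=\{|v|+|\Sigma(\gamma)|\leq M\}$ is convex, because $|\Sigma|$ is convex, and it contains the data for large $M$. Theorem \ref{thm:main}(ii) applies.
\end{proof}

The corollary covers $\sigma(\gamma)=\gamma+\gamma^3$, with $z$ a sample path of a Brownian motion, with or without drift, or of a fractional Brownian motion of any Hurst index. For isentropic gas dynamics the invariant regions reach the vacuum. In that case part (ii) does not apply, and part (i) applies under the assumption that the approximations stay in a rectangle away from the vacuum.

\section{Rough systems II: Weak--strong uniqueness}\label{sec:uniq}

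We use the relative entropy method of Dafermos \cite{Daf79} and DiPerna \cite{DP79}. The new point is that the remainder in \eqref{eq:bal} is absorbed by the dissipation.

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $\phi(x)=\exp(-\sqrt{1+x^2})$, and fix $s<t\leq T$ with $\omega_{st}\leq1$. Put $v_h=u_{\tau_s(h)}$ and $\mu_\phi=\int_{(s,t]\times\R}\phi\,\dd\mu$, which is finite by \eqref{eq:bal}. In this proof, constants may have the same dependence as $C'$.

\step{Step 1: Test functions depending on the signal.} Let $\Psi(h,x)$ be Lipschitz with $|\Psi|+|\nabla\Psi|\lesssim\phi$. Assume that $\mu_P=0$ or that $\Psi$ does not depend on $h$. We claim that
\begin{multline}\label{eq:chain}
\langle\eta_P(u_t),\Psi_{z_t}\rangle-\langle\eta_P(u_s),\Psi_{z_s}\rangle=\int_{z_s}^{z_t}\big(\langle\eta_P(v_h),\partial_h\Psi_h\rangle+\langle q_P(v_h),\partial_x\Psi_h\rangle\big)\,\dd h\\
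-\int_{(s,t]\times\R}\Psi\,\dd\mu_P+O(\|P\|\,\omega_{st}\,\mu_\phi).
\end{multline}
By approximation we may take $\Psi$ smooth. Choose a monotone partition $h_0=z_s,\dots,h_k=z_t$, and set $t_j=\tau_s(h_j)$ and $t_{k+1}=t$. Between $h_j$ and $h_{j+1}$ we have $\tau_{t_j}=\tau_s$. Test \eqref{eq:bal} on $[t_j,t_{j+1}]$ against $\Psi_{h_j}$ and sum over $j$. Applying \eqref{eq:rem} on unit intervals, we see that the remainders add up to $O(\|P\|\omega_{st}\mu_\phi)$. The changes of test function contribute $\sum_j\langle\eta_P(v_{h_{j+1}}),\Psi_{h_{j+1}}-\Psi_{h_j}\rangle$. Since $\tau_s$ is monotone, $h\mapsto v_h$ has at most countably many discontinuities, and \eqref{eq:chain} follows as the mesh tends to zero.

\step{Step 2: Relative entropy.} Define
\begin{align*}
\eta(v|U)&=\eta_*(v)-\eta_*(U)-D\eta_*(U)(v-U),\\
q(v|U)&=q_*(v)-q_*(U)-D\eta_*(U)(f(v)-f(U)),\\
f(v|U)&=f(v)-f(U)-Df(U)(v-U).
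\end{align*}
On $K\times K$ we have $|q(v|U)|+|f(v|U)|\lesssim|v-U|^2\lesssim\eta(v|U)\lesssim|v-U|^2$. Put $H_r=\int\phi\,\eta(u_r|U_{z_r})\,\dd x$. Apply \eqref{eq:chain} to $P_*$ with $\Psi=\phi$, and to the components of $(u,f(u))$ with $\Psi=-\phi D\eta_*(U)$. Using the equation for $U$ and the symmetry of $D^2\eta_*Df$, we obtain
\[
\delta H_{st}+\mu_\phi=\int_{z_s}^{z_t}\!\!\int\Big(\phi'\,q(v_h|U_h)-\phi\,\partial_xU_h\cdot D^2\eta_*(U_h)f(v_h|U_h)\Big)\dd x\,\dd h+O(\omega_{st}\mu_\phi).
\]
Since $z_{\tau_s(h)}=h$, this gives
\[
\delta H_{st}+\mu_\phi\leq C\omega_{st}\Big(\sup_{[s,t]}H+\mu_\phi\Big).
\]
Therefore $\sup_{[s,t]}H\leq2H_s$ whenever $C\omega_{st}\leq1/2$. We conclude by dividing $[0,T]$ into finitely many such intervals.
\end{proof}

\section{Rough systems III: A priori estimates}\label{sec:apriori}

Throughout this section $z$ is locally Lipschitz and $u$ is an entropy solution with values in $K$.

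\subsection{General strategy}
Theorem \ref{thm:apriori} will follow by scaling from the next estimate.

\begin{proposition}\label{prop:unit}
There is a constant $R_0\geq2$ with the following property. Let $I=[s,t]$, and assume that $\bar J_{sr}:=\int\rho(x)J_{sr}(x)\,\dd x$ satisfies $\|\bar J_{sr}\|\leq1$ for all $r\in I$. Then
\[
\int_{-2}^2\|J_{st}(x)\|\,\dd x\lesssim|z_t-z_s|+\mu(I\times[-R_0,R_0]).
\]
\end{proposition}

The proof has three parts.

\smallskip\noindent
$(i)$ We collect the primitives of all entropies into a potential $Y$ with values in $\cE^*$. The defect of an increment of $Y$ is controlled by the dissipation, whatever the path does in between (Section \ref{subsec:defect}).

\smallskip\noindent
$(ii)$ By Proposition \ref{prop:rigid}, $Y$ is then almost a function of its two coordinates $Y(E_1)$ and $Y(E_2)$. So is $z$, which is itself a coordinate of $Y$.

\smallskip\noindent
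$(iii)$ Along the level curves of $Y(E_2)$, the coordinate $Y(E_1)$ moves in the same direction as $z$, up to the dissipation. A dyadic decomposition shows that $z$ is almost a strictly increasing function of this coordinate. We can therefore invert the relation (Section \ref{subsec:loops}).

\subsection{The potential}\label{subsec:pot}
We work under the assumption of Proposition \ref{prop:unit}. For $r\geq s$ and $P\in\cE$, set
\begin{equation}\label{eq:Y}
Y(r,x)(P)=\int\rho(x_0)\int_{x_0}^x\eta_P(u_r(x'))\,\dd x'\,\dd x_0-\bar J_{sr}(P).
\end{equation}
At times which are not regular, $\eta_P(u_r)$ is replaced by its right limit. Then $Y(r,x)\in\cE^*$ is $1$-Lipschitz in $x$, and $\|Y(r,x)\|\leq|x|+2$ for $r\in I$. On the constant pairs,
\begin{equation}\label{eq:triv}
Y(r,x)(1,0)=x,\qquad Y(r,x)(0,1)=z_s-z_r .
\end{equation}
In the sense of distributions,
\begin{equation}\label{eq:dY}
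\partial_xY(P)=\eta_P(u),\qquad\partial_rY(P)=-q_P(u)\,\dot z+M(P),
\end{equation}
where $M(\dd r,x)(P)=-\int\rho(x_0)\int_{x_0}^x\mu_P(\dd r,\dd x')\,\dd x_0$. Define $m(A)=\mu(A\times[-R_0,R_0])$. By \eqref{eq:muP}, for $r<r'$ and a.e.\ $|x|\leq R_0$,
\begin{equation}\label{eq:YJ}
\|Y(r',x)-Y(r,x)+J_{rr'}(x)\|\lesssim m((r,r']).
\end{equation}
In particular Proposition \ref{prop:unit} is immediate if $m(I)>1$. We assume from now on that $m(I)\leq1$.

We call $y=Y(r,x)(E_2)$ the \emph{label} of $(r,x)$. For each $r$, the map $x\mapsto y$ is an increasing bijection of $\R$, bi-Lipschitz with uniform constants. Let $\bY(r,y)$ be the value of $Y$ at time $r$ and label $y$. It is Lipschitz in $y$, and $\|\bY(r,y)\|\lesssim1+|y|$ for $r\in I$. Choose a constant $L$ such that the points of $I\times[-2,2]$ have labels in $[-L,L]$. For a compact interval $I'\subset I$, put
\[
D(I',y)=m(I')+\sup_{r,r'\in I'}\|\bY(r,y)-\bY(r',y)\| .
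\]
There is a constant $D_0\geq L$ such that $D(I',y)\leq D_0$ for $|y|\leq L$. All the points $(r,x)$ used below to estimate $M$ satisfy $|x|\leq C(L+D_0)$. None of these constants depends on $R_0$, and we fix $R_0$ so that these points satisfy $|x|\leq R_0-1$.

To justify the chain rule we mollify. A superscript $\ep$ denotes the average over $[r,r+2\ep]\times[x-\ep,x+\ep]$ against a product of translates of $\rho_\ep$; for $m$ we average in time only. From \eqref{eq:muP}, for small $\ep$,
\begin{equation}\label{eq:Mep}
\|M^\ep(r,x)\|\lesssim m^\ep(r)\quad\text{if }|x|\leq R_0-1,\qquad\|\partial_xM^\ep(r,x)\|\lesssim\mu^\ep(r,x).
\end{equation}
Let $\bY^\ep$ be $Y^\ep$ expressed in its own labels $Y^\ep(E_2)$. By \eqref{eq:YJ}, for the labels under consideration,
\begin{equation}\label{eq:Yep}
\|\bY^\ep(r,y)-\bY(r,y)\|\lesssim\ep\,\big(1+\|\dot z\|_{L^\infty(s,t+1)}\big)+m((r,r+2\ep]).
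\end{equation}
Thus $\bY^\ep\to\bY$ pointwise. Consider the image of the measure $\mu^\ep$ on $I\times[1-R_0,R_0-1]$ under $(r,x)\mapsto(r,Y^\ep(r,x)(E_2))$. Along a sequence $\ep\to0$, which we fix, it converges weakly to a measure $\tilde\mu$ on $I\times\R$ of mass at most $m(I)$.

\subsection{Estimate of the defect}\label{subsec:defect}
For $t_0\in I'\subset I$, define
\[
e(t_0,y;I')=\sup_{t'\in I',\ y'\in\R}\df\big(\bY(t_0,y)-\bY(t',y')\big).
\]
This is a Lipschitz function of $y$, with a uniform constant.

\begin{lemma}\label{lem:defect}
Let $I'\subset I$ be a compact interval, $t_0\in I'$ and $|y_0|\leq L$. If $D(I',y_0)\leq D\leq D_0$ and $0<\varrho\leq D$, then
\begin{equation}\label{eq:def1}
\int_{|y-y_0|\leq\varrho}e(t_0,y;I')\,\dd y\lesssim\varrho\,m(I')+D\,\tilde\mu\big(I'\times[y_0-C_1D,y_0+C_1D]\big),
\end{equation}
where $C_1$ is a constant. In particular, for every $t_0\in I$,
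\begin{equation}\label{eq:def2}
\int_{-L}^Le(t_0,y;I)\,\dd y\lesssim m(I).
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat one $i$-family $\Phi\in\mathcal F$.

\step{Step 1: An almost stationary quantity.} Put $\chi^\xi=\Phi^\xi\1_{w_i>\xi}$, so that $\Phi_+[g]=\int g(\xi)\chi^\xi\,\dd\xi$. Although $\chi^\xi\notin\cE$, formula \eqref{eq:Y} defines $Y(r,x)(\chi^\xi)$ for a.e.\ $r$. Its mollification $Y^\ep(\chi^\xi)$ is smooth in $(r,x)$ and bounded measurable in $\xi$. We define $M^\ep(\chi^\xi)$ by the mollified version of \eqref{eq:dY}. By \eqref{eq:Mep} and approximation, for every Lipschitz function $g$,
\begin{equation}\label{eq:Mchi}
\Big|\int g\,M^\ep(\chi^\xi)\,\dd\xi\Big|\lesssim\|g\|_{W^{1,\infty}}\,m^\ep(r),\qquad\Big|\int g\,\partial_xM^\ep(\chi^\xi)\,\dd\xi\Big|\lesssim\|g\|_{W^{1,\infty}}\,\mu^\ep(r,x),
\end{equation}
the first bound being valid for $|x|\leq R_0-1$.

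We have $c\leq\partial_xY^\ep(\Phi^\xi)\leq C$ and $0\leq\partial_xY^\ep(\chi^\xi)\leq\partial_xY^\ep(\Phi^\xi)$. Therefore the relation
\[
Y^\ep(r,x)(\chi^\xi)=N^\xi\big(r,Y^\ep(r,x)(\Phi^\xi)\big)
\]
defines a smooth function $N^\xi(r,\cdot)$ on $\R$, whose slope is $n^\xi=\partial_xY^\ep(\chi^\xi)/\partial_xY^\ep(\Phi^\xi)\in[0,1]$. Differentiating in $r$ gives
\begin{equation}\label{eq:dN}
(\partial_rN^\xi)\big(r,Y^\ep(r,x)(\Phi^\xi)\big)=\big(M^\ep(\chi^\xi)-n^\xi M^\ep(\Phi^\xi)+Z^\xi\big)(r,x),
\end{equation}
where
\[
Z^\xi=n^\xi\,\big(q_{\Phi^\xi}(u)\dot z\big)^\ep-\big(\1_{w_i(u)>\xi}\,q_{\Phi^\xi}(u)\dot z\big)^\ep .
\]
Since $n^\xi\to\1_{w_i(u)>\xi}$ a.e., dominated convergence shows that $Z^\xi\to0$ in $L^1_\loc(\dd r\,\dd x\,\dd\xi)$. This is the cancellation which removes the path from the estimate.

\step{Step 2: Reduction to $\partial_rN$.} Put $p^\xi(y)=\bY^\ep(t_0,y)(\Phi^\xi)$ and $\ell=\bY^\ep(t_0,y)-\bY^\ep(t',y')$. Then
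\[
\ell(\chi^\xi)=\big[N^\xi(t_0,p^\xi)-N^\xi(t',p^\xi)\big]+\big[N^\xi(t',p^\xi)-N^\xi(t',p^\xi-\ell(\Phi^\xi))\big].
\]
The second bracket lies between $0$ and $\ell(\Phi^\xi)$. Hence, uniformly in $t'\in I'$ and $y'\in\R$,
\begin{equation}\label{eq:eps}
\df_\Phi(\ell)\leq\int_{I'}\Gamma(r,y)\,\dd r,\qquad\Gamma(r,y):=\sup_{\|g\|_{C^1}\leq1}\Big|\int g(\xi)\,(\partial_rN^\xi)(r,p^\xi(y))\,\dd\xi\Big| .
\end{equation}

\step{Step 3: Integration in the label.} Fix $r\in I'$, and let $x_r$ be the point with mollified label $y_0$ at time $r$. For small $\ep$, \eqref{eq:Yep} gives $\|Y^\ep(r,x_r)-\bY^\ep(t_0,y)\|\lesssim D$, uniformly in $r\in I'$ and $|y-y_0|\leq\varrho$. Define $X^\xi(y)$ by $Y^\ep(r,X^\xi(y))(\Phi^\xi)=p^\xi(y)$. Then
\begin{equation}\label{eq:X}
|X^\xi(y)-x_r|\lesssim D,\qquad c\leq\partial_yX^\xi\leq C,\qquad|\partial_\xi X^\xi|\lesssim D .
\end{equation}
For the last bound, note that $\partial_\xi X^\xi$ is the value of $\bY^\ep(t_0,y)-Y^\ep(r,X^\xi)$ on the pair $\partial_\xi\Phi^\xi$, divided by $\partial_xY^\ep(\Phi^\xi)$.

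We evaluate \eqref{eq:dN} at $x=X^\xi(y)$ and write
\[
M^\ep(r,X^\xi)(\chi^\xi)=M^\ep(r,x_r)(\chi^\xi)+\int_{x_r}^{X^\xi}\partial_xM^\ep(r,x)(\chi^\xi)\,\dd x .
\]
By \eqref{eq:Mchi} and \eqref{eq:Mep}, the terms $M^\ep(r,x_r)(\chi^\xi)$ and $n^\xi M^\ep(\Phi^\xi)$ contribute $O(m^\ep(r))$ to $\Gamma(r,y)$. By \eqref{eq:X}, the contribution of $Z^\xi$ tends to zero after integration in $(r,y)$.

For the remaining term, let $g_y$ be any measurable choice of functions with $\|g_y\|_{C^1}\leq1$. By Fubini's theorem, the integral over $|y-y_0|\leq\varrho$ of this term tested against $g_y$ equals
\[
\iint G(x,\xi)\,\partial_xM^\ep(r,x)(\chi^\xi)\,\dd\xi\,\dd x,
\]
where
\[
G(x,\xi)=\int_{|y-y_0|\leq\varrho}g_y(\xi)\big(\1_{x_r<x<X^\xi(y)}-\1_{X^\xi(y)<x<x_r}\big)\,\dd y .
\]
The function $G$ vanishes unless $|x-x_r|\leq CD$. When $\xi$ is replaced by $\xi'$, \eqref{eq:X} shows that the indicators change only on a set of $y$ of measure $O(D|\xi-\xi'|)$. Hence $\|G(x,\cdot)\|_{W^{1,\infty}}\lesssim D$, and \eqref{eq:Mchi} yields
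\[
\int_{I'}\int_{|y-y_0|\leq\varrho}\Gamma\,\dd y\,\dd r\lesssim\varrho\int_{I'}m^\ep\,\dd r+D\int_{I'}\int_{|x-x_r|\leq CD}\mu^\ep\,\dd x\,\dd r+o(1).
\]
The points in the last integral have labels within $C_1D$ of $y_0$. Let $\ep\to0$, using \eqref{eq:eps}, Fatou's lemma, and upper semicontinuity of the mass of closed sets. This proves \eqref{eq:def1}. Taking $I'=I$, $y_0=0$ and $\varrho=D=D_0$ gives \eqref{eq:def2}.
\end{proof}

\subsection{Erasing the loops}\label{subsec:loops}

\begin{lemma}\label{lem:theta}
For a.e.\ $y\in[-L,L]$ there is a measurable $\alpha:I\to[c,C]$ such that the path $\theta_r=\int_s^r\alpha\,\dd z$ satisfies, for all $r<r'$ in $I$,
\begin{equation}\label{eq:theta}
\big|\big(\bY(r',y)-\bY(r,y)\big)(E_1)-\delta\theta_{rr'}\big|\lesssim m([r,r']).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:dY} and \eqref{eq:Mep}, at the point $(r,x)$ with mollified label $y$,
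\[
\partial_r\bY^\ep(r,y)(E_1)=\frac{(\eta_{E_1}(u))^\ep}{(\eta_{E_2}(u))^\ep}\,\big(q_{E_2}(u)\dot z\big)^\ep-\big(q_{E_1}(u)\dot z\big)^\ep+O(m^\ep(r)).
\]
Put $a=\eta_{E_1}(q_{E_2}/\eta_{E_2}-q_{E_1}/\eta_{E_1})$, which is positive on $K$ by \eqref{eq:E}. The first two terms on the right add up to $a(u)\dot z$, up to an error which tends to zero in $L^1_\loc(\dd r\,\dd x)$. The error therefore tends to zero in $L^1(\dd r\,\dd y)$ and, along a subsequence, in $L^1(\dd r)$ for a.e.\ $y$. For such $y$, let $\alpha$ be a weak-$*$ limit point of the values of $a(u)$ along the curve with mollified label $y$. Integrating over $[r,r']$ and passing to the limit gives \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unit}]
Let $\ep_0>0$ be a small constant, fixed in Steps 1 and 2. Call $y\in[-L,L]$ \emph{good} if Lemma \ref{lem:theta} applies to $y$ and
\begin{equation}\label{eq:good}
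\tilde\mu(I\times[y-\varrho,y+\varrho])\leq\ep_0\,\varrho\qquad\text{for all }\varrho>0 .
\end{equation}
By the maximal inequality, the other labels form a set of measure $O(m(I)/\ep_0)$. We fix a good label $y$.

\step{Step 1: A single loop.} Let $I'=[r,r']\subset I$, put $D=D(I',y)$, and set $\beta=\tilde\mu(I'\times[y-C_1D,y+C_1D])$. If $D=0$ the bounds below are trivial. Otherwise $\beta\leq C_1\ep_0D\leq D$ for small $\ep_0$. Since $e$ is Lipschitz, \eqref{eq:def1} gives
\[
e(r_1,y;I')\lesssim\varrho+m(I')+D\beta/\varrho\qquad\text{for }r_1\in I',\ 0<\varrho\leq D .
\]
We optimize in $\varrho$ and apply \eqref{eq:rigid} to $\bY(r_1,y)-\bY(r_2,y)$, which vanishes on $E_2$. With \eqref{eq:theta} this gives, for $r_1,r_2\in I'$,
\begin{equation}\label{eq:soft}
\|\bY(r_1,y)-\bY(r_2,y)\|\lesssim|\theta_{r_1}-\theta_{r_2}|+m(I')+\sqrt{D\beta}.
\end{equation}
Take the supremum over $r_1,r_2$. As $\sqrt{D\beta}\lesssim\sqrt{\ep_0}\,D$, for small $\ep_0$ we obtain $D\lesssim\osc_{I'}\theta+m(I')$.

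Suppose now that $\theta_r=\theta_{r'}$ and $\osc_{I'}\theta\leq d'$. Then \eqref{eq:soft} and \eqref{eq:triv} imply
\begin{equation}\label{eq:oneloop}
|z_{r'}-z_r|\lesssim m(I')+\Big(d'\,\tilde\mu\big(I'\times[y-Cd',y+Cd']\big)\Big)^{1/2}.
\end{equation}
Indeed, $D\lesssim d'$ if $m(I')\leq d'$, while $\sqrt{D\beta}\leq D\lesssim m(I')$ otherwise.

\step{Step 2: Summing over loops.} Suppose that $\theta_{s'}=0$, $\theta_{t'}=d>0$ and $0\leq\theta\leq d$ on some interval $[s',t']\subset I$. We claim that
\begin{equation}\label{eq:mono}
z_{t'}-z_{s'}\geq c\,d-C\,m(I).
\end{equation}
The interval between the first and the last visit of $\theta$ to $d/2$ in $[s',t']$ is the \emph{loop} of generation $0$. On the interval before it, $\theta$ crosses $[0,d/2]$ without leaving it. On the interval after it, $\theta$ crosses $[d/2,d]$ in the same way. Repeat the construction on these two intervals, and so on. In generation $k$ we obtain $2^k$ loops $I_{k,j}$, possibly reduced to points. On each of them $\theta$ has equal endpoint values and oscillation at most $d2^{-k}$. All these closed intervals are pairwise disjoint.

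By \eqref{eq:oneloop}, the Cauchy--Schwarz inequality and \eqref{eq:good}, the absolute increments of $z$ over the loops add up to at most a constant times
\[
m(I)+\sum_{k\geq0}\big(d2^{-k}\big)^{1/2}\,2^{k/2}\,\big(\ep_0\,d2^{-k}\big)^{1/2}\lesssim m(I)+\sqrt{\ep_0}\,d .
\]
Let $F$ be the set obtained from $[s',t']$ by removing the interiors of the loops. By construction the restriction of $\theta$ to $F$ is nondecreasing. Hence $\alpha\dot z\geq0$ a.e.\ on $F$. The loops do not contribute to $\theta_{t'}-\theta_{s'}$, so $\int_F\alpha\dot z\,\dd r=d$. Consequently $\int_F\dot z\,\dd r\geq d/\sup\alpha$. This proves \eqref{eq:mono} if $\ep_0$ is small enough, and we now fix $\ep_0$.

\step{Step 3: Conclusion.} Put $\hat e(y)=e(s,y;I)+e(t,y;I)$ and $d=|\theta_t|$. Assume that $\theta_t>0$; the case $\theta_t<0$ is symmetric. Let $t'$ be the first time at which $\theta=d$, and let $s'$ be the last zero of $\theta$ before $t'$. Since $\theta_{s'}=\theta_s$ and $\theta_{t'}=\theta_t$, relations \eqref{eq:rigid}, \eqref{eq:theta} and \eqref{eq:triv} give
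\[
|z_{s'}-z_s|+|z_t-z_{t'}|\lesssim m(I)+\hat e(y).
\]
Together with \eqref{eq:mono} this yields $d\lesssim|z_t-z_s|+m(I)+\hat e(y)$, which is also true if $d=0$. Using \eqref{eq:rigid} once more, we get for good labels
\[
\Delta(y):=\|\bY(t,y)-\bY(s,y)\|\lesssim|z_t-z_s|+m(I)+\hat e(y).
\]
For the other labels we have $\Delta\leq D_0$. By \eqref{eq:def2}, it follows that
\[
\int_{-L}^L\Delta(y)\,\dd y\lesssim|z_t-z_s|+m(I).
\]
Finally, let $|x|\leq2$ and let $y$ be the label of $(t,x)$. By \eqref{eq:triv}, the point with label $y$ at time $s$ is within distance $\Delta(y)$ of $x$. Hence $\|Y(t,x)-Y(s,x)\|\leq2\Delta(y)$. We integrate in $x$ and use \eqref{eq:YJ}.
\end{proof}

\subsection{Passage to arbitrary scales}
The function $u(t,x_0+dx)$ is an entropy solution for the path $z/d$. Its net flux and dissipation are those of $u$, rescaled in space and divided by $d$. Put $Q(x_0,d)=[x_0-R_0d,x_0+R_0d]$. Proposition \ref{prop:unit} then says that, if $\|(\rho_d*J_{sr})(x_0)\|\leq d$ for all $r\in[s,t]$,
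\begin{equation}\label{eq:scaled}
\frac1d\int_{|x-x_0|\leq2d}\|J_{st}(x)\|\,\dd x\lesssim|z_t-z_s|+\mu([s,t]\times Q(x_0,d)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:apriori}]
Write $\omega=\omega_{st}$. For a Lipschitz function $\phi\geq0$ with compact support, the entropy balance gives
\begin{equation}\label{eq:entbal}
\int_{[s,t]\times\R}\phi\,\dd\mu\leq C\|\phi\|_{L^1}+\Big|\int\phi'(x)\,J_{st}(x)(P_*)\,\dd x\Big| .
\end{equation}
If $\omega=0$ then $J_{st}=0$, and the theorem follows from \eqref{eq:entbal}. Assume that $\omega>0$.

\step{Step 1: Bound on the averaged flux.} Fix $x_0$ and set $d=2C_0\omega$, where $C_0\geq1$ is a large constant. Cut $[s,t]$ at the successive times at which the norm of $(\rho_d*J)(x_0)$, measured from the previous cutting time, reaches $d$. On each completed interval $I_j$, estimate \eqref{eq:scaled} applies. For a suitable $C_0$ it gives
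\[
d\leq C_0\big(\omega+\mu(I_j\times Q(x_0,d))\big),\qquad\text{that is,}\qquad\mu(I_j\times Q(x_0,d))\geq\omega .
\]
There are thus at most $2\mu([s,t]\times Q(x_0,d))/\omega$ completed intervals, and
\begin{equation}\label{eq:avg}
\|(\rho_d*J_{st})(x_0)\|\lesssim d+\mu([s,t]\times Q(x_0,d)).
\end{equation}

\step{Step 2: Proof of \eqref{eq:ap1}.} For $R\geq R_0d$, let $S=\sup_{x_1}\mu([s,t]\times[x_1-R,x_1+R])$. This is finite by \eqref{eq:entbal}, since $z$ is Lipschitz on $[s,t]$. Use \eqref{eq:entbal} with $\phi=\rho_d*\phi_0$. Here $\phi_0\geq0$ equals $1$ on $[x_1-2R,x_1+2R]$, vanishes outside $[x_1-3R,x_1+3R]$, and satisfies $|\phi_0'|\leq1/R$. By \eqref{eq:avg} and Fubini's theorem,
\[
S\leq CR+C\frac dR\,S .
\]
Taking for $R$ a large constant multiple of $d$, we get $S\lesssim\omega$. This proves the second bound in \eqref{eq:ap1}. The balance laws also give, for a.e.\ $x<x'$,
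\[
\|J_{st}(x)-J_{st}(x')\|\lesssim|x-x'|+\mu([s,t]\times[x,x']).
\]
Combined with \eqref{eq:avg}, this proves the first bound.

\step{Step 3: Closed loops.} Assume that $z_s=z_t$. By \eqref{eq:ap1}, we may apply \eqref{eq:scaled} at every $x_0$ with $d$ a large constant multiple of $\omega$. Summing over centres in $B$ spaced at distance $d$, we obtain
\begin{equation}\label{eq:loop}
\int_B\|J_{st}(x)\|\,\dd x\lesssim\omega\,\mu([s,t]\times B^{C\omega}).
\end{equation}

\step{Step 4: Proof of \eqref{eq:ap2}.} Assume that $z_t\geq z_s$, the other case being symmetric. Put $\bar z_r=\min(z_t,\max_{[s,r]}z)$. The set $\{r\in(s,t):z_r\neq\bar z_r\}$ is a union of disjoint open intervals $(s_j,t_j)$. On each of them $\bar z$ is constant, and $z_{s_j}=z_{t_j}$. Outside these intervals, $z$ and $\bar z$ have the same derivative a.e. Changing variables in the integral with respect to $\bar z$, we find
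\begin{equation}\label{eq:erase}
J_{st}(P)=\cI_{st}(q_P(u))+\sum_jJ_{s_jt_j}(P).
\end{equation}
Each time belongs to at most two of the intervals $[s_j,t_j]$. So \eqref{eq:ap2} follows by summing \eqref{eq:loop}.
\end{proof}

\section{Rough systems IV: Existence}\label{sec:exist}

We now assume Hypothesis \ref{hyp:red}. Compensated compactness cannot be applied in the time variable, because $\dot z^n$ is unbounded. We apply it in the variable $h$ which parametrizes the levels of the path. Lemma \ref{lem:defect} then transfers the compactness to individual times.

\subsection{Compactness at a fixed time}
Fix $c_0>0$ so small that, by \eqref{eq:ap1}, $\omega_{st}\leq c_0$ implies $\|J_{st}\|\leq1$ a.e.

\begin{lemma}\label{lem:comp}
Let $u^n$ be entropy solutions with values in $K$, driven by locally Lipschitz paths $z^n$, with dissipations $\mu^n$. Let $I_n$ be compact intervals such that $\osc_{I_n}z^n=c_0$ and $\mu^n(I_n\times[-n,n])\to0$. If $t_n\in I_n$ is regular for $u^n$, then $(u^n_{t_n})$ is relatively compact in $L^1(-2,2)$.
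\end{lemma}

\begin{proof}
We pass to subsequences freely.

\step{Step 1: Compactness at some time.} Choose $s_n<s_n'$ in $I_n$ with $|z^n_{s_n'}-z^n_{s_n}|=c_0$. We treat the case of a positive increment; the other case only changes a sign. For $0<h<c_0$, let $r_n(h)$ be the first time after $s_n$ at which $z^n=z^n_{s_n}+h$, and put $v^n_h=u^n_{r_n(h)}$. Since $z^n$ maps null sets to null sets, $r_n(h)$ is regular for a.e.\ $h$. By \eqref{eq:erase}, for every $P\in\cE$,
\begin{equation}\label{eq:v}
\partial_h\eta_P(v^n)+\partial_xq_P(v^n)=-\hat\mu^n_P-\partial_x\Lambda^n_P\qquad\text{in }(0,c_0)\times\R .
\end{equation}
Here $\hat\mu_P^n$ is the image of $\mu^n_P$ under the running maximum of $z^n-z^n_{s_n}$. The measure $\Lambda_P^n$ is the sum, over the erased loops, of a Dirac mass at the level of the loop times the net flux $J^n_{s_jt_j}(x)(P)\,\dd x$. By \eqref{eq:muP} and \eqref{eq:loop}, both measures tend to zero locally in total variation.

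Multiply \eqref{eq:v} by a cut-off function and apply $(1-\Delta_{h,x})^{-1/2}$. In view of the left hand side, the result is bounded in $L^4$. In view of the right hand side and the Calder\'on--Zygmund weak type estimate, it tends to zero in $L^{1,\infty}$. It therefore tends to zero in $L^2$, so \eqref{eq:v} tends to zero in $H^{-1}_\loc$. (See \cite{CDM} for a general div--curl lemma under such assumptions.)

By the div--curl lemma \cite{Tar}, the Young measure of $(v^n)$ satisfies the relation in Hypothesis \ref{hyp:red} almost everywhere. So $v^n$ converges in $L^1_\loc$. Choosing a suitable level $h$, we obtain regular times $r_n\in I_n$ such that $u^n_{r_n}\to v$ in $L^1_\loc(\R)$ for some $v:\R\to K$.

\step{Step 2: Transfer to the time $t_n$.} Let $\nu_x$ be the Young measure of $(u^n_{t_n})$, and let $Y^n$ be the potential \eqref{eq:Y} of $u^n$ on $I_n$. The functionals $Y^n(t_n,x)-Y^n(r_n,x')$ converge weakly-$*$ to a limit $\ell_{x,x'}$, which satisfies
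\begin{equation}\label{eq:ell}
\ell_{x,x'}(P)=\ell_{0,0}(P)+\int_0^x\langle\nu_{\bar x},\eta_P\rangle\,\dd\bar x-\int_0^{x'}\eta_P(v(\bar x))\,\dd\bar x .
\end{equation}
By \eqref{eq:def2} and the uniform Lipschitz bound on $e$, we have $\df_\Theta(\ell_{x,x'})=0$ for all $|x|\leq2$ and $x'\in\R$. Write $\eta^\xi=\eta_{\Theta^\xi}$. According to \eqref{eq:ell}, the density $k_+^\Theta$ associated with $\ell_{x,x'}$ by \eqref{eq:k} is
\[
k(\xi;x,x')=k(\xi;0,0)+\int_0^x\langle\nu_{\bar x},\eta^\xi\1_{w_1>\xi}\rangle\,\dd\bar x-\int_0^{x'}(\eta^\xi\1_{w_1>\xi})(v(\bar x))\,\dd\bar x .
\]
For a.e.\ $\xi$, it lies between $0$ and $\ell_{x,x'}(\Theta^\xi)$ for all rational $x,x'$, and hence for all $|x|\leq2$ and $x'\in\R$.

Fix such a $\xi$. The equation $\ell_{x,x'}(\Theta^\xi)=0$ defines an increasing bi-Lipschitz map $x\mapsto x'(x)$, along which $k(\xi;x,x'(x))=0$. Differentiating these two identities in $x$ and taking the quotient, we get
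\[
\frac{\langle\nu_x,\eta^\xi\1_{w_1>\xi}\rangle}{\langle\nu_x,\eta^\xi\rangle}=\1_{w_1(v(x'(x)))>\xi}\qquad\text{for a.e. }x\in(-2,2).
\]
Since $\eta^\xi>0$, it follows that $\nu_x(w_1>\xi)\in\{0,1\}$ for a.e.\ $(x,\xi)$. Thus $w_1$ is $\nu_x$-almost surely constant. The same argument with $\tilde\Theta$ applies to $w_2$, so $\nu_x$ is a Dirac mass for a.e.\ $x\in(-2,2)$.
\end{proof}

\begin{corollary}\label{cor:mod}
For every $\ep>0$ there is $N\geq1$ with the following property. Let $u$ be an entropy solution with values in $K$, let $I$ be a compact interval, and let $t\in I$ be regular. If $0<W\leq1/N$, $c_0W\leq\osc_Iz$ and $R\geq1$, then
\[
\sup_{|y|\leq W/N}\int_{-R}^R|u_t(x+y)-u_t(x)|\,\dd x\lesssim R\,\ep+N^2\mu(I\times[-R-2,R+2]).
\]
\end{corollary}

\begin{proof}
Shrinking $I$ around $t$, we may assume that $\osc_Iz=c_0W$. Lemma \ref{lem:comp} and a contradiction argument provide $N$ such that
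\[
\osc_Iz=c_0,\quad\mu(I\times[-N,N])\leq\frac1N\quad\Longrightarrow\quad\sup_{|y|\leq1/N}\int_{-1}^1|u_t(x+y)-u_t(x)|\,\dd x\leq\ep .
\]
Apply this at scale $W$ around the points $x_j=jW\in[-R,R]$. If $\mu(I\times[x_j-NW,x_j+NW])\leq W/N$, the interval $[x_j-W,x_j+W]$ contributes at most $\ep W$. The number of other points is $O\big(N^2\mu(I\times[-R-2,R+2])/W\big)$, and each of them contributes $O(W)$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By \eqref{eq:ap1}, the measures $\mu^n$ are locally bounded, and the paths $t\mapsto u^n_t$ are weakly equicontinuous on compact time intervals. Along a subsequence, $\mu^n$ converges vaguely to a measure $\mu$. Moreover, there is a weakly continuous $u$ such that $u^n_{t_n}\rightharpoonup u_t$ whenever $t_n\to t$.

\step{Step 1: Strong convergence.} We claim that $u^n_{t_n}\to u_t$ in $L^1_\loc$ if $t_n\to t$ and $t_n$ is regular for $u^n$. The entropy $\eta_*$ is uniformly convex on the convex hull of $K$. It is therefore enough to prove that
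\begin{equation}\label{eq:limsup}
\limsup_n\,\langle\eta_*(u^n_{t_n}),\phi\rangle\leq\langle\eta_*(u_t),\phi\rangle
\end{equation}
for every nonnegative $\phi\in C_c^\infty(-R,R)$ and every $R\geq1$. If $b_n<t_n$ is regular or equal to $0$, the entropy inequality and \eqref{eq:ap1} give
\begin{equation}\label{eq:decr}
\langle\eta_*(u^n_{t_n}),\phi\rangle\leq\langle\eta_*(u^n_{b_n}),\phi\rangle+C_\phi\osc_{[b_n,t_n]}z^n .
\end{equation}
Let $a\in[0,t]$ be the smallest time such that $z$ is constant on $[a,t]$. By \eqref{eq:ap1} we have $u_t=u_a$. If $a=0$, then \eqref{eq:limsup} follows from \eqref{eq:decr} with $b_n=0$.

Suppose that $a>0$. Given $\ep>0$, take $N$ from Corollary \ref{cor:mod}. Choose $a'<a$ such that
\[
\mu\big([a',a)\times[-R-2,R+2]\big)\leq\ep/N^2 .
\]
By minimality of $a$, there is $a''\in(a',a)$ such that $z$ is not constant on $[a',a'']$. Fix $0<W\leq\min(\ep,1/N)$ with $c_0W<\osc_{[a',a'']}z$, and put $d=W/N$.

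Let $b\in(a'',a)$ and choose regular times $b_n\to b$. Corollary \ref{cor:mod}, applied on $[a',(a+b)/2]$, gives
\[
\limsup_n\|u^n_{b_n}-\rho_d*u^n_{b_n}\|_{L^1(-R,R)}\lesssim R\,\ep .
\]
Since $\rho_d*u^n_{b_n}\to\rho_d*u_b$ locally uniformly, \eqref{eq:decr} implies
\[
\limsup_n\,\langle\eta_*(u^n_{t_n}),\phi\rangle\leq\langle\eta_*(\rho_d*u_b),\phi\rangle+C_{\phi,R}\,(\ep+\omega_{bt}).
\]
The number $d$ does not depend on $b$. We let $b\uparrow a$, and then $\ep\to0$, to obtain \eqref{eq:limsup}.

\step{Step 2: Continuity in time.} Apply Step 1 to a constant sequence. It shows that for any entropy solution, the value at each time is the strong limit of the values at nearby regular times. Hence every entropy solution belongs to $C([0,\infty);L^1_\loc)$, and all positive times are regular. Step 1 now says that $u^n_{t_n}\to u_t$ whenever $t_n\to t$. Thus $u$ is strongly continuous, takes values in $K$, and $u^n\to u$ in $C([0,T];L^1_\loc)$ for every $T$.

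\step{Step 3: The equation.} By \eqref{eq:ap1} and the separability of $\cE$, we can extract a further subsequence such that, for all $t$ and $P$, the function $J^n_{0t}(P)$ converges weakly-$*$ in $L^\infty$ to some $J^P_t$. We have $\|\delta J_{st}^P\|_{L^\infty}\lesssim\|P\|\omega_{st}$. By \eqref{eq:muP} we may also assume that $\mu^n_P\to\mu_P$ for all $P$. The balance law passes to the limit. Since $u$ and $J^P$ are continuous in time, the measures $\mu_P$ give no mass to any time slice, and the first identity in \eqref{eq:bal} holds for all $s<t$.

Let $\tau^n_s$ denote the first passage times of $z^n$. If $h$ lies strictly between $z_s$ and $z_t$ and is a continuity point of the monotone function $\tau_s$, then $\tau_s^n(h)\to\tau_s(h)$. By Step 2 and dominated convergence, the first passage integrals of $q_P(u^n)$ converge in $L^1_\loc$ to $\cI_{st}(q_P(u))$. We can now let $n\to\infty$ in \eqref{eq:ap2}. The $L^1$ norm is weakly lower semicontinuous and the mass of compact sets is upper semicontinuous, so we obtain \eqref{eq:rem}.
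\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Choose piecewise linear paths $z^n$, with nonzero slopes, which converge locally uniformly to $z$. For fixed $n$, we construct an entropy solution by DiPerna's method \cite{DP}. Consider
\[
\partial_tu^\ep+\dot z^n\,\partial_xf(u^\ep)=\ep\,\partial_x^2u^\ep,\qquad u^\ep(0)=\rho_\ep*u_0 .
\]
The set $K$ is convex, and the normals to its sides are left eigenvectors of $\dot z^nDf$, whatever the sign of $\dot z^n$. By the theorem of Chueh, Conley and Smoller \cite{CCS}, $K$ is invariant, so $u^\ep$ exists globally and takes values in $K$. The balance of $\eta_*$ bounds $\ep|\partial_xu^\ep|^2$ in $L^1_\loc$.

On each interval where $\dot z^n$ is constant, the entropy productions are then compact in $H^{-1}_\loc$. The div--curl lemma and Hypothesis \ref{hyp:red} give a subsequence which converges a.e.\ as $\ep\to0$. Its limit $u^n$ is an entropy solution with values in $K$, path $z^n$ and initial datum $u_0$. Part (i), applied to $(u^n)$, produces a pathwise entropy solution of \eqref{eq:main}.
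\end{proof}

\end{document}
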